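# Global dynamics near the ground state energy for the gKdV equations with large even power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $L^2$ supercritical generalized Korteweg–de Vries equation with a large even power $p$. We classify the $H^1$ solutions which have the mass of the soliton $Q$ and an energy at most slightly *above* that of $Q$. Such a solution either scatters, or converges locally to a soliton, or its amplitude has upper limit at least $p^2/100$ times that of $Q$. No symmetry, sign or decay is assumed, and all negative energies are included. We then study, for negative times, the special solutions and the multi-solitons classified by Combet. In particular, for any $N$ given solitons, some multi-soliton is pure radiation as $t\to-\infty$.

## 1. Introduction

### 1.1. The generalized Korteweg–de Vries equation

Let $p>5$ be an integer. We study real solutions of
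$$\partial_tu+\partial_x^3u+\partial_x(u^p)=0,\qquad u(0)\in H^1(\mathbb R).\tag{gKdV}$$
The problem is locally well posed in $H^1$ [13], and a solution extends as long as its $H^1$ norm is bounded. We write $(T_-,T_+)$ for its lifespan. The flow preserves
$$M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac1{p+1}\int u^{p+1},$$
and is invariant under $(t,x)\mapsto(-t,-x)$.

Let $Q$ be the positive even $H^1$ solution of $Q''+Q^p=Q$. The solitons are the functions $Q_c(x-ct-x_0)$, where $Q_c=c^{1/(p-1)}Q(\sqrt c\,\cdot)$. By scaling, any nonzero solution may be assumed to satisfy $M(u)=M(Q)$. We set
$$d(u)=\inf_{y\in\mathbb R}\|u-Q(\cdot-y)\|_{H^1}.$$

Solitons are unstable [2]. The solutions which converge to them were classified by Combet, after the existence result [5] for multi-solitons. Below, $Y^+$ is the eigenfunction of the linearized equation which decays in time, at the rate $e_0>0$.

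**Theorem 1.1** ([3, 4]). *Let $p>5$.*

*(i) There are two solutions $U^{\pm1}$ such that, for every $s\ge1$ and for $t$ large,*
$$\|U^{\pm1}(t,\cdot+t)-Q\mp e^{-e_0t}Y^+\|_{H^s}\le C_se^{-2e_0t}.$$
*If a solution satisfies $d(u(t))\to0$ as $t\to+\infty$, then it is $Q(x-t)$, $U^1$ or $U^{-1}$, up to translations.*

*(ii) Let $0<c_1<\dots<c_N$, $x_j\in\mathbb R$, $R_j=Q_{c_j}(x-c_jt-x_j)$ and $R=\sum R_j$. The multi-solitons, that is, the solutions with $\|u(t)-R(t)\|_{H^1}\to0$ as $t\to+\infty$, form an $N$-parameter family.*

### 1.2. Dynamics away from the solitons

Theorem 1.1 and the invariant manifolds of [10] describe solutions only while they are close to solitons. For the Schrödinger equation, the global picture is known below, at and slightly above the ground state energy: see [12, 7, 19]. Those proofs use a virial identity which has no direct counterpart for (gKdV). Here the following results are known.

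- For the defocusing equation, Tao [20] proved that the centers of mass and energy separate. This led to scattering theorems for $p=5$ [6] and for odd $p>5$ [9].
- For the focusing equation with $p=5$, the dynamics below and near the mass of $Q$ was recently determined in [22, 23].
- For $p>5$, solutions below the ground state are global [8]. The preprint [24] obtains scattering under mass and energy conditions below that threshold.
- Self-similar blow up is known for real $p$ slightly above $5$ [15, 16]. For integer powers, strong growth of perturbed solitons is observed numerically [1].

### 1.3. Main results and outline of the paper

**Theorem 1.2.** *There exists $p_0$ such that, for every even $p\ge p_0$, the following holds for some $\varepsilon>0$. If $u$ is a solution with*
$$M(u)=M(Q),\qquad E(u)<E(Q)+\varepsilon,$$
*then exactly one of the following occurs.*

- **(S)** *$T_+=+\infty$ and $u$ scatters: $\|u(t)-e^{-t\partial_x^3}u_+\|_{H^1}\to0$ for some $u_+\in H^1$.*
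- **(T)** *$T_+=+\infty$, $\limsup_{t\to+\infty}d(u(t))\le1$, and there exist $c>0$ and $y(t)$ such that $\|u(t)-Q_c(\cdot-y(t))\|_{H^1(x>t/10)}\to0$.*
- **(G)** *$\displaystyle\limsup_{t\to T_+}\max_xu(t,x)\ge\frac{p^2}{100}\,Q(0)$.*

For $E(u)\le E(Q)$, the alternative can be read from the data. We will see that $U^{\pm1}$ can be renamed $U^\pm$ so that $\|\partial_xU^-\|_{L^2}<\|Q'\|_{L^2}<\|\partial_xU^+\|_{L^2}$.

**Theorem 1.3.** *Let $p\ge p_0$ be even, $M(u)=M(Q)$ and $E(u)\le E(Q)$.*

*(i) If $\|u_x(0)\|_{L^2}>\|Q'\|_{L^2}$, then (G) holds, unless $u$ is a translate of $U^+$. Moreover, $\sup_{t,x}U^+>\frac{p^2}{100}Q(0)$.*

*(ii) If $\|u_x(0)\|_{L^2}<\|Q'\|_{L^2}$, then (S) holds, unless $u$ is a translate of $U^-$. Moreover, $U^-$ is global and scatters as $t\to-\infty$.*

**Theorem 1.4.** *Let $p\ge p_0$ be even and $N\ge2$. For any speeds and positions, the family of Theorem 1.1 (ii) contains:*

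*(i) global solutions which scatter as $t\to-\infty$;*

*(ii) solutions whose supremum exceeds $\frac{p^2}{100}Q_{c_N}(0)$.*

**Remark 1.5.** Case (G) contains finite time blow up, but we do **not** prove that solutions in case (G) blow up. A soliton with the amplitude in (G) is narrower than $Q$ by a factor $(p/10)^{p-1}$. We do not compute $p_0$, and we do not treat small or odd powers.

**Remark 1.6.** We claim no novelty for scattering strictly below the ground state, which we prove because we need it in a uniform form. The main points are the classification above the ground state energy, the analysis on the side of large gradient, and Theorem 1.4.

The proof uses one Lyapunov functional on each side of the soliton. Near $Q$, both derivatives are bounded below *linearly* in $d(u)$. This absorbs the localization errors, so that both functionals can be taken bounded.

Section 2 contains variational and perturbative facts. Section 3 treats the side of small gradient, with Tao's functional localized in the spirit of [6, 9], and with the compactness method of Kenig and Merle [12]. Section 4 treats the other side, with the interaction functional of the conservation laws for $u$ and $u^2$. This is a div-curl quantity in the sense of Tartar [21], and it can be seen as a nonlinear version of the functional of [2]. Section 5 contains a one-pass argument, modelled on [19], and the proofs of Theorems 1.2 and 1.3. Section 6 is devoted to multi-solitons.

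## 2. Preliminary results

### 2.1. Notation and variational properties

From now on $p=2k+1$ is even, so $k$ is a half-integer. We divide $u$ and $Q$ by $Q(0)$, multiply $M$ and $E$ by constants, and keep the same letters. Thus
$$u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=(k+1)u^p,$$
$$M(u)=\int u^2,\qquad E(u)=\int(u_x^2-u^{p+1}).$$
Now $Q=\cosh^{-1/k}(kx)$ and $Q'^2=Q^2(1-Q^{p-1})$. Put $\nu=\frac{k-2}{k+2}$. Then
$$M_0:=M(Q)=\int_0^1\frac{dt}{\sqrt{1-t^k}}=1+O(1/k),\qquad E_0:=E(Q)=\nu M_0,$$
$$K_0:=\int Q'^2=\int_0^1\sqrt{1-t^k}\,dt=\frac{kM_0}{k+2},\qquad P_0:=\int Q^{p+1}=\frac{2M_0}{k+2},$$
and $M_0+E_0=2K_0$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2$. We set
$$\alpha(u)=\sup_xu-1,\qquad\mathcal W=\{u\in H^1:\ M(u)\le M_0,\ E(u)\le E_0,\ \|u_x\|^2\le K_0\}.$$

We will often use the classical trick of Bogomolny and Modica–Mortola. If $v\in H^1$ takes the value $1$, and if $a,b\ge0$ on the range of $v$, then
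$$\int\big(a(v)v_x^2+b(v)v^2\big)\ge2\int\sqrt{ab}\,|vv_x|\ge2\int_0^1\sqrt{a(\sqrt t)\,b(\sqrt t)}\,dt.\tag{2.1}$$

Let $M(u)=M_0$, and let $A>0$ denote either $\max u$ or $\|u\|_\infty$. We write
$$u(x)=Av(A^2x),\qquad\kappa=A^{2k-4},\qquad\bar\omega=\nu A^{-4}=\nu\kappa^{-2/(k-2)},\tag{2.2}$$
and $K=\int v_x^2$, $P=\int v^{p+1}$, $\tilde P=\int|v|^{p+1}$. Then $M(v)=M_0$ and $E(u)=A^4(K-\kappa P)$.

By (2.1), we have $K-P\ge E_0$, and even $K-\tilde P\ge E_0$ when $A=\|u\|_\infty$. Suppose that $K-P=E_0$. Equality in (2.1) shows that $v$ is a translate of $Q$, possibly with a flat piece inserted at the top. The value of the mass excludes the flat piece. Hence
$$E(u)\ge E_0A^4+(A^{4-2k}-1)\int u^{p+1},\tag{2.3}$$
with equality only if $v$ is a translate of $Q$.

**Lemma 2.1.** *(i) If $M(u)\le M_0$ and $\|u_x\|^2\le K_0$, then $E(u)\ge(1-\frac2k)\|u_x\|^2$. The set $\mathcal W$ is invariant under the flow, and solutions in $\mathcal W$ are global.*

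*(ii) Let $M(u)=M_0$, $E(u)\le E_0$ and $d(u)>0$. If $u\in\mathcal W$, then $\|u\|_\infty<1$. Otherwise $\alpha(u)>0$.*

*(iii) For each $\delta>0$ there is $\varepsilon>0$ such that $M(u)=M_0$, $E(u)\le E_0+\varepsilon$ and $\alpha(u)\le-\delta$ imply $\|u_x\|^2<K_0$.*

*(iv) On any subset of $\{M=M_0\}$ which is bounded in $H^1$,*
$$d(u)^2\le C\big(\alpha(u)^2+(E(u)-E_0)_+\big).$$

*Proof.* (i) Let $y=\|u_x\|^2$. The sharp Gagliardo–Nirenberg inequality gives $E(u)\ge y-\frac2kK_0(y/K_0)^{k/2}$, hence the first claim. A solution can leave $\mathcal W$ only through $y=K_0$. There the inequality is an equality, so the solution is a soliton.

(ii) The function $\Theta(A)=E_0A^4+P_0(A^{4-2k}-1)$ has derivative $4E_0(A^3-A^{3-2k})$. Thus $\Theta(A)>E_0$ for $A\ne1$.

In $\mathcal W$ we have $\int u^{p+1}\le P_0$, so (2.3) excludes $\|u\|_\infty>1$. Outside $\mathcal W$ we have $\int u^{p+1}>K_0-E_0=P_0$, so (2.3) excludes $\max u<1$. The case $A=1$ is the equality case of (2.3).

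(iii) Suppose that $\|u_x\|^2\ge K_0$. Then $\int u^{p+1}\ge P_0-\varepsilon$, so $A=\max u$ is bounded below. By (2.3), $\Theta(A)\le E_0+C\varepsilon$. For $\varepsilon$ small this contradicts $A\le1-\delta$.

The proof of (iv) is in the Appendix. ∎

### 2.2. Conservation laws

For smooth solutions, set $e=u_x^2-u^{p+1}$. Direct computation gives
$$(\partial_t+\partial_x^3)u=-f(u)_x,\qquad(\partial_t+\partial_x^3)u^2=j_x,\qquad(\partial_t+\partial_x^3)e=q_x,\tag{2.4}$$
where
$$j=3u_x^2-(2k+1)u^{p+1},\qquad q=3u_{xx}^2-4f'(u)u_x^2+f(u)^2.$$

### 2.3. Perturbation theory

Let $X(I)=L^5_xL^{10}_t(\mathbb R\times I)$. By [13], if $w_t+w_{xxx}=G_x$ on $I\ni t_0$, then
$$\|w\|_{L^\infty_tL^2_x}+\|w\|_{X(I)}\le C\big(\|w(t_0)\|+\|G\|_{L^1_xL^2_t}\big).\tag{2.5}$$
An $H^1$ solution belongs to $X(I)$ when $I$ is compact, because $f(u)_x\in L^1_tL^2_x$.

**Lemma 2.2.** *(i) There is $\eta\in(0,\frac12)$ such that, if $M(u)\le M_0$ and $|u|\le\eta$ on $I\times\mathbb R$, then $\|u\|_{X(I)}\le C$.*

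*(ii) Let $u$ be a solution on $I$, and let $\tilde u_t+(\tilde u_{xx}+f(\tilde u))_x=G_x$. Assume that $|u|$, $|\tilde u|$ and $\|\tilde u\|_{X(I)}$ are bounded by $B$. If*
$$\gamma=\|u(t_0)-\tilde u(t_0)\|+\|G\|_{L^1_xL^2_t}$$
*is small in terms of $B$, then $\|u-\tilde u\|_{L^\infty_tL^2_x\cap X(I)}\le C(B)\gamma$.*

*(iii) A solution which is bounded in $H^1$ on $[0,\infty)$ and belongs to $X([0,\infty))$ scatters.*

*Proof.* For (i), estimate (2.5) gives $\|u\|_X\le C+C\eta^{p-5}\|u\|_X^5$, and we conclude by continuity.

For (ii), use $|f(a)-f(b)|\le C(B)(a^4+b^4)|a-b|$. Split $I$ into $C(B)$ intervals on which $\|\tilde u\|_X$ is small, and apply (2.5) on each of them, as in [14, Section 3].

For (iii), the same splitting bounds the difference quotients of $u$ in $X$, so $u_x\in X$. Thus $f(u)$ and $f(u)_x$ belong to $L^1_xL^2_t$, and the Duhamel integral converges in $H^1$. ∎

We will also use two known results.

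**Weak continuity** [4, Lemma 3.4]. If solutions $u_n$ are uniformly bounded in $H^1$ on $[0,T]$ and $u_n(0)\rightharpoonup u(0)$ in $H^1$, then the solution $u$ exists on $[0,T]$ and $u_n(T)\rightharpoonup u(T)$.

**Asymptotic stability** [17, Theorem 1]. There is $\delta_0>0$ such that, if a solution satisfies $d(u(t))\le\delta_0$ for all large $t$, then the convergence in (T) holds.

## 3. The side of small gradient

### 3.1. Positivity of Tao's functional

For $\ell\in[1,\infty]$, let $\phi_\ell(x)=\cosh^{-2}(x/\ell)$, so that $\phi_\infty=1$. Let $W=M_0^{-1}\phi_\ell*u^2$. For $u,g\in H^1$, define
$$\mathcal T^g_\ell(u)=\int\Big(6u_x(Wg)_x+W\big(-3g^2-4f'(u)u_x^2+f(u)^2\big)\Big)-\frac1{M_0}\int(\phi_\ell*j)\,e.$$
Set $\mathcal T_\ell=\sup_g\mathcal T^g_\ell$, with values in $(-\infty,\infty]$. It is lower semicontinuous in $(u,1/\ell)\in H^1\times[0,1]$. For $u\in H^2$, it equals $\int Wq-M_0^{-1}\int(\phi_\ell*j)e$.

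We write $\mathcal T^\flat_\ell(u)$ for the value at $g=(k+1)|u|^{p-1}u-u$. At $u=Q$ this choice is $g=-Q''$, which is optimal.

**Proposition 3.1.** *Let $k$ be large, $u\in\mathcal W$, $M(u)=M_0$ and $d(u)>0$. Then $\mathcal T_\infty(u)>0$. If $d(u)$ is small, then $\mathcal T^\flat_\infty(u)\ge c\,d(u)$.*

*Proof.* We use (2.2) with $A=\|u\|_\infty<1$. Put
$$\sigma=1-\kappa,\qquad L=\log(1/\kappa),\qquad\omega=(K-\kappa P)/M_0.$$
From $E(u)\le E_0$ and $K-\tilde P\ge E_0$, we get
$$\nu M_0+\sigma\tilde P\le\omega M_0\le\bar\omega M_0.\tag{3.1}$$
Until the last sentence of the proof, constants do not depend on $k$.

*Step 1: Small $\kappa$.* We may assume $v\in H^2$, since otherwise $\mathcal T_\infty(u)=\infty$. We may also assume $|v(0)|=1$, so that $v_x(0)=0$. Let $F=\kappa f(v)$ and $w=v_{xx}+\frac K{M_0}v$. Then
$$A^{-8}\mathcal T_\infty(u)=3\|v_{xx}\|^2+4(F,v_{xx})+\|F\|^2-3\omega^2M_0+(2k-2)\omega\kappa P.$$
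We use $\|v_{xx}\|^2=\|w\|^2+K^2/M_0$, $\tilde P\le K$ and $4(F,w)\ge-\|w\|^2-4\|F\|^2$. This gives
$$A^{-8}\mathcal T_\infty(u)\ge2\|w\|^2-Ck^2\kappa^2\tilde P-Ck\kappa K\tilde P.\tag{3.2}$$

Suppose first that $1\le L\le\theta k$, where $\theta$ is a small absolute constant. By (3.1), $\tilde P\le CL/k$, and
$$\int_0^\infty(v_x+v)^2+\int_{-\infty}^0(v_x-v)^2=K+M_0-2\le CL/k.$$
The function $\zeta=v_x+v$ satisfies $1=\zeta(0)^2\le2\|\zeta\|_{L^2(\mathbb R_+)}\|\zeta_x\|$, and $\|\zeta_x\|\le\|w\|+C$. Hence $\|w\|^2\ge ck/L$ if $\theta$ is small. The negative terms in (3.2) are at most $Ck\kappa L$. So (3.2) is positive for $\kappa\le\kappa_1$, where $\kappa_1$ is a small absolute constant.

Suppose next that $L\ge\theta k$. The function $v_x^2+\frac K{M_0}v^2$ has derivative $2wv_x$ and equals $K/M_0$ at $0$. Therefore $\|w\|^2\ge K/M_0^2$. Moreover $K\ge E_0$, $\tilde P\le M_0$ and $\kappa\le e^{-\theta k}$. So (3.2) is positive for $k$ large.

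*Step 2: Reduction to an explicit integral for $\kappa_1\le\kappa<1$.* Let $s=|v|^{p-1}$ and $\beta=A^{-4}$. Put
$$a_1=2\kappa(k+1)(2k+1),\qquad a_2=2\kappa^2(k+1)^2,\qquad c_k=6k+(2k-2)\nu.$$
Expanding $\mathcal T^\flat_\infty$ and using $v^{p-1}\le s$, we find
$$A^{-8}\mathcal T^\flat_\infty(u)\ge\int(a_1sv_x^2-a_2s^2v^2)+\big(6k\beta+(2k-2)\omega\big)\kappa P-3(\beta+\omega)^2M_0.$$
By (3.1), $|\omega-\nu|+|\beta-1|\le C\sigma/k$ and $\tilde P\le C/k$. We may therefore replace $(\beta,\omega)$ by $(1,\nu)$, at the cost of an error $C\sigma/k$.

Let $\Lambda=(a_2-c_k\kappa)/\sigma$, which exceeds $c_k$ for $k$ large. We add the nonpositive quantity
$$\Lambda(K-\kappa P-\bar\omega M_0)+\Lambda\Big(\int v^2-M_0\Big).$$
Under the integral, the coefficient of $v_x^2$ becomes $\Lambda+a_1s$. The coefficient of $v^2$ is at least
$$\Lambda-(\Lambda-c_k)\kappa s-a_2s^2=(1-s)(\Lambda+a_2s).$$
By (2.1), $A^{-8}\mathcal T^\flat_\infty(u)\ge\Psi-C\sigma/k$, where, with $s=t^k$,
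$$\Psi=2\Lambda\int_0^1\sqrt{1-s}\left(\sqrt{\Big(1+\frac{a_1s}\Lambda\Big)\Big(1+\frac{a_2s}\Lambda\Big)}-1\right)dt-\Lambda(\bar\omega-\nu)M_0-3(1+\nu)^2M_0.$$

*Step 3: The limit $k\to\infty$.* We have $\int_0^1s\sqrt{1-s}\,dt=\frac{2K_0}{3k+2}$. Hence, as $\kappa\to1$,
$$\frac\Psi{M_0}\longrightarrow\frac{4k(k+1)}{k+2}-\frac{4k^3+8k}{(k+2)^2}-\frac{12k^2}{(k+2)^2}=0.$$

Let $h=1/k$, so that $dt=hs^{h-1}ds$. For $h_0$ small, the functions $h^2a_1$, $h^2a_2$ and $h^2\sigma\Lambda$ are smooth and positive on $\{\kappa_1\le\kappa\le1,\ 0\le h\le h_0\}$. At $h=0$ they equal $4\kappa$, $2\kappa^2$ and $2\kappa^2$. It follows that $h\Psi$ and $\partial_\kappa(h\Psi)$ extend continuously to this rectangle. Since $\Psi$ vanishes at $\kappa=1$, the function $h\Psi/\sigma$ also extends continuously. At $h=0$,
$$\frac{h\Psi}\sigma=\frac{4\kappa^2}{\sigma^2}(G-L),\qquad G=\int_0^1\sqrt{1-s}\,\chi(s)\,ds,$$
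where
$$\chi(s)=\frac{\sqrt{(1+as)(1+bs)}-1}s,\qquad a=2(e^L-1),\qquad b=1-e^{-L}.$$

The function $\chi$ is convex, because
$$\chi(s)=\frac{a+b}2-\frac1\pi\int_b^a\frac s{1+\tau s}\sqrt{(a-\tau)(\tau-b)}\,d\tau.$$
Jensen's inequality gives $G\ge\frac23\chi(\frac25)$. Moreover,
$$\Big(1+\frac{2a}5\Big)\Big(1+\frac{2b}5\Big)=\frac{28e^L-2e^{-L}-1}{25}\ge\Big(1+\frac{3L}5\Big)^2+\frac{4L^2}{25}.$$
Therefore $G-L\ge\frac{2L^2}{15(1+L)}$.

Thus $h\Psi/\sigma$ is positive on the segment $h=0$, including at $\kappa=1$. For $k$ large, we obtain $A^{-8}\mathcal T^\flat_\infty(u)\ge ck\sigma$. Finally, if $d(u)$ is small, then $\sigma\ge1-A=|\alpha(u)|\ge c\,d(u)$ by Lemma 2.1 (iv). ∎

### 3.2. Rigidity of compact solutions

**Proposition 3.2.** *Let $u\neq0$ be a solution in $\mathcal W$ whose orbit $\{u(t):t\in\mathbb R\}$ is precompact in $H^1$ modulo translations. Then $u$ is a soliton.*

*Proof.* Rescaling to the mass $M_0$ keeps $u$ in $\mathcal W$, so we assume $M(u)=M_0$. For $\ell<\infty$, define
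$$\mathcal I(u)=\frac\ell{M_0}\iint\tanh\Big(\frac{x-y}\ell\Big)u^2(x)e(y)\,dx\,dy.$$
It is bounded on $\mathcal W$, and $\mathcal I(Q)=0$ by parity. For smooth solutions, (2.4) gives $\frac d{dt}\mathcal I=\mathcal T_\ell$, because the terms with three derivatives cancel. In particular, $\mathcal T^\flat_\ell(Q)=\mathcal T_\ell(Q)=0$. By approximation and Fatou's lemma, every $H^1$ solution satisfies
$$\mathcal I(u(t_2))-\mathcal I(u(t_1))\ge\int_{t_1}^{t_2}\mathcal T_\ell(u(t))\,dt.$$

We claim that $\mathcal T_\ell\ge c\,d$ on the orbit when $\ell$ is large. The difference $\mathcal T^\flat_\ell-\mathcal T^\flat_\infty$ vanishes at $Q$. It is a sum of double integrals with kernel $\phi_\ell-1$ or $\phi_\ell'$, in which both factors are at least quadratic in $(u,u_x)$. Its second differential is therefore bounded near $Q$, uniformly in $\ell$. Its differential at $Q$ tends to $0$ in $H^{-1}$ as $\ell\to\infty$, by dominated convergence. Hence
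$$|\mathcal T^\flat_\ell(u)-\mathcal T^\flat_\infty(u)|\le o_\ell(1)\,d(u)+Cd(u)^2.$$
By Proposition 3.1, the claim holds where $d\le\delta$, for some $\delta>0$.

The part of the closure of the orbit where $d\ge\delta$ is compact modulo translations, and $\mathcal T_\infty>0$ on it. There the claim follows from lower semicontinuity.

Consequently $\int_{\mathbb R}d(u(t))\,dt<\infty$. So $\mathcal I(u(t))\to0$ along a sequence $t\to+\infty$ and along a sequence $t\to-\infty$. This forces $\int_{\mathbb R}d(u(t))\,dt=0$. ∎

### 3.3. Compactness argument

Let $\mathcal S=M+E$. For $s\le2K_0$, let $(H_s)$ be the following property: for every $s'<s$, the solutions in $\mathcal W$ with $\mathcal S\le s'$ are uniformly bounded in $X(\mathbb R)$.

**Lemma 3.3.** *Assume $(H_s)$. Let $u_n$ be solutions on intervals $I_n\ni0$, uniformly bounded in $H^1$. Suppose that*
$$M(u_n)\le M_0,\quad\|\partial_xu_n(0)\|^2\le K_0,\quad\limsup E(u_n)\le E_0,\quad\limsup\mathcal S(u_n)\le s.$$
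*Suppose also that $\|u_n(0)\|_\infty\ge\eta$ and $\|u_n\|_{X(I_n)}\to\infty$, infinite values being allowed. Then, after translation, a subsequence of $u_n(0)$ converges in $H^1$ to an element of $\mathcal W$.*

*Proof.* After translation and extraction, $u_n(0)=\varphi+r_n$ with $\varphi\ne0$ and $r_n\rightharpoonup0$. The quantities $M$, $\|\partial_x\cdot\|^2$ and $E$ split additively up to $o(1)$. By Lemma 2.1 (i), $E(\varphi)>0$, and $E(r_n)\ge0$ for $n$ large. It follows that $\varphi\in\mathcal W$, and that $r_n\in\mathcal W$ for $n$ large.

Suppose that $r_n\not\to0$. Along a subsequence, $\mathcal S(\varphi)$ and $\mathcal S(r_n)$ are then at most some $s'<s$. The solutions $U$ and $V_n$ with data $\varphi$ and $r_n$ are thus bounded in $X(\mathbb R)$.

By weak continuity, $V_n\to0$ pointwise and boundedly. Approximating $U$ in $X$ by bounded functions with compact support, we get
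$$\|f(U+V_n)-f(U)-f(V_n)\|_{L^1_xL^2_t}\le C\|UV_n\|_{L^{5/2}_xL^5_t}\to0.$$
Lemma 2.2 (ii), with $\tilde u=U+V_n$, now bounds $\|u_n\|_{X(I_n)}$. This is a contradiction. ∎

**Proposition 3.4.** *Property $(H_{2K_0})$ holds. A solution in $\mathcal W$ which belongs to neither $X(\mathbb R_+)$ nor $X(\mathbb R_-)$ is a translate of $Q(x-t)$.*

*Proof.* Let $s$ be the largest number in $[0,2K_0]$ for which $(H_s)$ holds. By Lemma 2.2 (i), $s>0$.

*Step 1: Solutions with $\mathcal S\le s$.* Let $u\in\mathcal W$ satisfy $\mathcal S(u)\le s$ and have infinite norm in both time directions. We show that its orbit is precompact modulo translations.

Let $t_n$ be a sequence of times. If $\|u(t_n)\|_\infty\ge\eta$, we apply Lemma 3.3. Otherwise, let $t_n'<t_n$ be the last earlier time at which $\|u\|_\infty=\eta$. It exists by Lemma 2.2 (i). After translation and extraction, $u(t_n')\to\varphi$.

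If $t_n-t_n'\to\infty$, the solution with data $\varphi$ is bounded by $\eta$ for $t\ge0$. Lemma 2.2 (i) and (ii) then give $u\in X(\mathbb R_+)$, which is excluded. So $t_n-t_n'$ is bounded along a subsequence, and we conclude by continuity of the flow.

By Proposition 3.2, $u$ is a soliton. Since $u\in\mathcal W$, its speed is $1$ and $\mathcal S(u)=2K_0$.

*Step 2: $s=2K_0$.* Otherwise, there are solutions $u_n\in\mathcal W$ with $\limsup\mathcal S(u_n)\le s$ and $\|u_n\|_{X(\mathbb R)}\to\infty$. Choose the origin of time so that both norms $\|u_n\|_{X(\mathbb R_\pm)}$ tend to infinity. Then move it forward to the first time at which $\|u_n\|_\infty\ge\eta$. By Lemma 2.2 (i), both norms still tend to infinity.

Lemma 3.3 gives a limit in $\mathcal W$ with $\mathcal S\le s$. By Lemma 2.2 (ii), its solution has infinite norm in both directions. This contradicts Step 1. ∎

## 4. The side of large gradient

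Let $A_p=(k/4)^2$, so that $A_p>p^2/100$. Define
$$\mathcal D(u)=\int\big(ku^{p+2}-3uu_x^2\big).$$
Multiplying the equation of $Q$ by $Q^2$ and using $Q'^2=Q^2-Q^{p+1}$, we find $\mathcal D(Q)=0$.

Since $p$ is even, a bound from above on $u$ controls the gradient:
$$u\le A_p\quad\Longrightarrow\quad\|u_x\|^2\le E(u)+A_p^{p-1}M(u).\tag{4.1}$$

### 4.1. A virial inequality

**Proposition 4.1.** *Let $k$ be large. If $M(u)=M_0$ and $1<\max u\le A_p$, then*
$$\mathcal D(u)\ge c\,\alpha(u)-\frac C{\alpha(u)}\,(E(u)-E_0)_+.$$

*Proof.* We use (2.2) with $A=\max u$, so that $1<\kappa\le(k/4)^{4k-8}$. Let $r=v^{p-1}$. We have
$$K-\kappa P\le\bar\omega M_0+(E(u)-E_0)_+.$$
Hence, for all $\Lambda\ge3$ and $\Gamma\ge0$,
$$A^{-5}\mathcal D(u)+\Lambda(E(u)-E_0)_+\ge\Phi:=\int\big(av_x^2+bv^2\big)-(\Lambda\bar\omega+\Gamma)M_0,$$
where
$$a=\Lambda-3v,\qquad b=\Gamma-\kappa r(\Lambda-kv).$$
Where $v<0$ we have $r<0$, so $a$ and $b$ are positive there. To apply (2.1), it is thus enough to consider $0\le v\le1$.

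We distinguish three ranges of $\kappa$. In Steps 1 to 3, constants do not depend on $k$.

*Step 1: $\kappa_2\le\kappa\le2^k$.* Take $\Lambda=\Gamma=k/2$. Then $a\ge\frac k2-3$ and
$$b=\frac k2\big(1-\kappa r(1-2v)\big)\ge\frac k2(1-2^{-k}).$$
By (2.1), the integral in $\Phi$ is at least $k-C$. Since $M_0=1+O(1/k)$ and $\bar\omega\le\kappa_2^{-2/k}$,
$$\Phi\ge\frac k2\big(1-\kappa_2^{-2/k}\big)-C.$$
The right-hand side tends to $\log\kappa_2-C$ as $k\to\infty$. We fix the absolute constant $\kappa_2$ so that $\Phi\ge1$ for $k$ large.

*Step 2: $\kappa\ge2^k$.* Take $\Lambda=4$ and $\Gamma=4\kappa(4/k)^{2k}$. Then $a\ge1$ and $b\ge0$, and $b\ge\kappa r$ where $v\ge\frac12$. By (2.1), the integral in $\Phi$ is at least
$$4\sqrt\kappa\int_{1/2}^1\xi^{k+1}d\xi\ge\frac{\sqrt\kappa}k.$$
The upper bound on $\kappa$ gives $\Gamma\le4\sqrt\kappa\,(4/k)^4$. So again $\Phi\ge1$.

*Step 3: $1<\kappa\le\kappa_2$.* Let $n=\kappa-1$ and take $\Lambda=\Gamma=\kappa k/n$. Then
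$$b=\Lambda(1-r)(1-n\vartheta),\qquad\vartheta=\frac{r(1-v)}{1-r}\in\Big[0,\frac1{2k}\Big].$$
We apply (2.1) and expand the square root in the small quantities $3v/\Lambda$ and $n\vartheta$. The remainder is $O(\Lambda^{-1}+\Lambda n^2k^{-2})=O(n/k)$. With $v=\sqrt t$ and $r=t^k$, we obtain
$$\Phi\ge\Lambda(\nu-\bar\omega)M_0-\int_0^1\sqrt{1-r}\,(3v+\kappa k\vartheta)\,dt-\frac{Cn}k.$$

The change of variable $t=Q^2(x)$ gives
$$\int_0^1\sqrt{1-r}\,(3v+k\vartheta)\,dt=3\int QQ'^2+k\int Q^{p+1}(1-Q)=kP_0-\mathcal D(Q)=kP_0.$$
Moreover, $1-v\le\frac{|\log r|}{2k}$ and $dt\le\frac{dr}{kr}$, so that $k\int_0^1\sqrt{1-r}\,\vartheta\,dt\le C/k$. Finally, $\nu M_0=\frac{k-2}2P_0$, and thus
$$\Lambda(\nu-\bar\omega)M_0\ge kP_0\,\frac{\kappa\log\kappa}n-\frac{Cn}k.$$
Since $kP_0\to2$, we conclude that
$$\Phi\ge kP_0\Big(\frac{\kappa\log\kappa}{\kappa-1}-1\Big)-\frac{Cn}k\ge cn.$$

Note that $n\ge\alpha(u)$ and $\alpha(u)\le A_p$. So in all three ranges, $\Phi\ge c\,\alpha(u)$ and $\Lambda\le C/\alpha(u)$, with constants depending on $p$. ∎

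### 4.2. A bounded Lyapunov functional

For $\ell\ge1$, define
$$\mathcal J(u)=-\frac12\iint\operatorname{sgn}(x-y)\,e^{-|x-y|/\ell}\,u(x)\,u^2(y)\,dx\,dy.$$
This functional is translation invariant, and it is Lipschitz on bounded subsets of $L^2$. It vanishes at $Q$.

**Corollary 4.2.** *There are $\ell,c,C>0$ with the following property. Let $u$ be a solution with $M(u)=M_0$, and let $\alpha=\alpha(u(t))$. At any time when $0<\alpha\le A_p-1$ and $E(u)\le E_0+c\alpha^2$, we have*
$$\frac d{dt}\mathcal J(u(t))\ge c\,\alpha,\qquad|\mathcal J(u(t))|\le C\alpha.$$

*Proof.* The derivative of the kernel $\operatorname{sgn}(x)e^{-|x|/\ell}$ is twice the Dirac mass, minus $\ell^{-1}e^{-|x|/\ell}$. Also $\int(fu^2+uj)=-\mathcal D(u)$. Hence (2.4) gives
$$\frac d{dt}\mathcal J=\mathcal D(u)+\mathcal R(u),$$
where
$$\mathcal R(u)=\frac1{2\ell}\iint e^{-|x-y|/\ell}\big(f(u(x))u^2(y)+u(x)j(y)\big)\,dx\,dy.$$
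Both $\mathcal D$ and $\mathcal R$ are continuous on $H^1$, so the identity holds for all $H^1$ solutions. Applied to the soliton, it gives $\mathcal R(Q)=0$.

By (4.1), $u(t)$ lies in a fixed bounded subset of $H^1$. On this set, the Cauchy–Schwarz inequality shows that $\mathcal R$ is Lipschitz with constant $C\ell^{-1/2}$. Lemma 2.1 (iv) gives $d(u)\le C\alpha$, and therefore $|\mathcal R(u)|\le C\ell^{-1/2}\alpha$.

The first inequality now follows from Proposition 4.1, with $c$ small and $\ell$ large. The second follows from $d(u)\le C\alpha$. ∎

## 5. Classification of the solutions

### 5.1. A one-pass argument

**Proposition 5.1.** *For each $\delta\in(0,\frac12)$ there is $\varepsilon>0$ such that the following holds. Let $u$ be a solution on $[0,\infty)$ with $M(u)=M_0$, $E(u)\le E_0+\varepsilon$ and $u\le A_p$. If $u$ does not scatter, then $|\alpha(u(t))|<\delta$ for all large $t$.*

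*Proof.* Write $\alpha(t)=\alpha(u(t))$. By (4.1), $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-2}$, with bounds depending only on $p$. By interpolation, $\alpha$ has a modulus of continuity depending only on $p$.

*Step 1: Upper bound.* There is $\tau=\tau(\delta)$ such that $\alpha(t_0)\ge\delta$ implies $\alpha\ge\delta/2$ on $[t_0,t_0+\tau]$. With the constants of Corollary 4.2, choose $\delta'\in(0,\delta/2)$ such that $2C\delta'<c\tau\delta/2$. Take $\varepsilon\le c\delta'^2$.

On the open set $\{\alpha>\delta'\}$, we have $\frac d{dt}\mathcal J\ge c\alpha$. Since $\mathcal J$ is bounded, every component of this set is bounded.

Consider a component which does not contain $t=0$. At both of its ends $\alpha=\delta'$, so $\mathcal J$ increases along it by at most $2C\delta'$. If $\alpha$ reached $\delta$ in this component, the increase would be at least $c\tau\delta/2$. This is impossible, and so $\alpha(t)<\delta$ for $t$ large.

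*Step 2: Lower bound.* Suppose that no $\varepsilon$ works. Then there are non-scattering solutions $u_n$ as in the statement, with $E(u_n)\le E_0+\frac1n$, such that $\alpha(u_n(t))\le-\delta$ at arbitrarily large times. By Lemma 2.2 (iii), $\|u_n\|_{X([t,\infty))}=\infty$ for every $t$.

We may assume that $\|u_n\|_\infty\ge\eta$ at these times. Otherwise we move to the first later time at which $\|u_n\|_\infty=\eta$, where $\alpha\le\eta-1\le-\delta$. Choose such a time $t_n$ with $\|u_n\|_{X([0,t_n])}\ge n$.

By Lemma 2.1 (iii), $\|\partial_xu_n(t_n)\|^2<K_0$ for $n$ large. By Proposition 3.4 and Lemma 3.3, after translation and extraction, $u_n(t_n)\to\varphi\in\mathcal W$.

Since $\alpha(\varphi)\le-\delta$, the function $\varphi$ is not a translate of $Q$. By Proposition 3.4, its solution belongs to $X(\mathbb R_+)$ or to $X(\mathbb R_-)$. Lemma 2.2 (ii) then bounds $u_n$ in $X([t_n,\infty))$ or in $X([0,t_n])$. Both are impossible. ∎

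### 5.2. Proof of Theorem 1.2

Assume that (G) fails. Then $u\le A_p$ from some time on, and $T_+=\infty$ by (4.1). If (S) fails too, Proposition 5.1 and Lemma 2.1 (iv) give
$$d(u(t))\le C(\delta+\sqrt\varepsilon)\qquad\text{for }t\text{ large}.$$
We fix $\delta$, then $\varepsilon$, so that the right-hand side is at most $\min(\delta_0,1)$. Asymptotic stability gives (T).

The three cases exclude one another. Indeed, $\|u(t)\|_\infty\to0$ in case (S), whereas in case (T) the upper limit of $\max u(t)$ lies in $(0,2]$. ∎

### 5.3. Proof of Theorem 1.3

The solutions $U^{\pm1}$ have mass $M_0$ and energy $E_0$. By Theorem 1.1 (i), for $t$ large,
$$\alpha(U^{\pm1}(t))=\pm Y^+(0)e^{-e_0t}+o(e^{-e_0t}),\qquad d(U^{\pm1}(t))\ge ce^{-e_0t},$$
the latter because $Y^+$ is not a multiple of $Q'$. Lemma 2.1 (iv) then shows that $Y^+(0)\ne0$. By Lemma 2.1 (ii), exactly one of the two solutions lies in $\mathcal W$. We call it $U^-$, and the other one $U^+$.

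Let $E(u)\le E_0$, and assume that neither (S) nor (G) holds. Proposition 5.1 applies for every $\delta$, so $d(u(t))\to0$. By Theorem 1.1 (i), $u$ is a soliton or a translate of $U^\pm$. By Lemma 2.1, (S) is impossible outside $\mathcal W$, and (G) is impossible in $\mathcal W$. This proves the first sentence of (i) and of (ii).

The solution $U^-$ does not scatter forward and is not a soliton. By Proposition 3.4 and Lemma 2.2 (iii), it belongs to $X(\mathbb R_-)$ and scatters backward.

Suppose finally that $U^+\le A_p$ on its whole lifespan. Then $U^+$ is global, and $\frac d{dt}\mathcal J\ge c\alpha>0$ on $\mathbb R$. Since $\mathcal J$ is bounded, $\alpha$ is integrable. Hence $\mathcal J\to0$ along sequences $t\to\pm\infty$, which contradicts strict monotonicity. ∎

## 6. Multi-solitons for negative times

For each $j$, let $U_j$ be one of $U^-$, $U^+$, $Q(x-t)$, rescaled to the speed $c_j$. For $T$ large, set
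$$V_j(t,x)=U_j(t-T,\,x-c_jT-x_j),\qquad V=\sum V_j,\qquad\Omega=f(V)-\sum f(V_j).$$
Then $V_t+(V_{xx}+f(V))_x=\Omega_x$.

**Proposition 6.1.** *There is $t_1$ such that, for all large $T$, there is a multi-soliton $\varphi_T$ on $[T+t_1,\infty)$, and*
$$\|\varphi_T(T+t_1)-V(T+t_1)\|_{H^1}\to0\qquad\text{as }T\to\infty.$$

We first deduce the theorem from this proposition.

*Proof of Theorem 1.4.* Let $I$ be an interval with right end $t_1$, on which each $U_j$ is bounded in $H^1$ and belongs to $X(I)$. The functions $V_j$ are translated apart as $T\to\infty$, so $\|\Omega\|_{L^1_xL^2_t(T+I)}\to0$.

Going backward from $T+t_1$, consider the times at which $\|\varphi_T-V\|_\infty\le1$. As long as this holds, conservation of energy bounds $\varphi_T$ in $H^1$. Lemma 2.2 (ii) then shows that $\varphi_T-V$ is small in $L^\infty_tL^2_x\cap X$, and hence in $L^\infty$. By continuity, $\varphi_T$ exists on $T+I$, and $\varphi_T-V\to0$ in $X(T+I)\cap L^\infty$.

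For (i), take $U^-$ for every $j$, and $I=(-\infty,t_1]$. We conclude by Theorem 1.3 and Lemma 2.2 (iii).

For (ii), take $U^+$ for $j=N$ and solitons for $j<N$. Let $I$ be a compact interval containing a time at which $\max U_N>\frac{p^2}{100}Q_{c_N}(0)$. ∎

*Proof of Proposition 6.1.* We follow the backward construction of [5] and [4, Section 3.3].

*Step 1: Setting.* Let $L_j=-\partial_x^2+c_j-f'(R_j)$ and $e_j=c_j^{3/2}e_0$. By [4, Lemma 2.5], there are smooth, exponentially localized functions $Y_j^+$ and $Z_j^\pm$, travelling with $R_j$, such that
$$L_j\partial_xZ_j^\pm=\mp e_jZ_j^\pm,\qquad(Y_j^+,Z_j^-)=1,\qquad(Z_j^\pm,\partial_xR_j)=0.$$
Moreover, $L_j$ is coercive in $H^1$ on the orthogonal complement of $Z_j^\pm$ and $\partial_xR_j$.

By Theorem 1.1 (i), there is $\gamma\in(0,e_1/2)$ such that $\|\Omega(t)\|_{H^3}\le Ce^{-2\gamma(t-T)}$ for $t\ge T+t_1$, when $t_1$ is large. Also, $\Omega(T+\cdot)\to0$ in $H^3$ as $T\to\infty$, locally uniformly in time. Hence there is $\eta_T\to0$ such that
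$$\|\Omega(t)\|_{H^3}\le\eta_T\lambda(t),\qquad\text{where}\quad\lambda(t)=\eta_Te^{-\gamma(t-T)}.$$

Let $\theta>0$ be small. Choose $t_1$ such that $\|V-R\|_{H^4}\le\theta$ for $t\ge T+t_1$. Take $T$ so large that $\eta_T$, $1/T$ and all interactions between distinct solitons are less than $\theta$. The constants below do not depend on $\theta$.

*Step 2: Estimates.* Let $u=V+z$ be a smooth solution with $\|z\|_{H^1}\le\lambda$. Put $g=f(V+z)-f(V)$ and $w=z_{xx}+g$, so that $z_t=-w_x-\Omega_x$. Define
$$\beta_j^\pm=(z,Z_j^\pm),\qquad a_j=\frac{(z,\partial_xR_j)}{\|\partial_xR_j\|^2},\qquad\tilde z=z-\sum a_j\partial_xR_j.$$
We test the equation of $z$ against $Z_j^\pm$ and $\partial_xR_j$, and use $L_j\partial_xR_j=0$. This gives
$$|\dot\beta_j^\pm\mp e_j\beta_j^\pm|\le C\theta\lambda,\qquad|\dot a_j|\le C\|\tilde z\|+C\theta\lambda.\tag{6.1}$$

Let $h(t,x)=h_0(x/t)$, where $h_0$ is smooth, positive and nonincreasing, equals $1/c_j$ near $c_j$, and is constant near $\pm\infty$. Let
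$$\mathcal F=(V+z)^{p+1}-V^{p+1}-2f(V)z,\qquad H=\int\big(h(z_x^2-\mathcal F)+z^2\big).$$
Integration by parts gives
$$\begin{aligned}\dot H={}&-\int h_x(w^2+2z_{xx}^2)+\int\big(h_t(z_x^2-\mathcal F)+h_{xxx}z_x^2+2h_xz_xg_x\big)\\&-2\int(hV_t+V_x)\big(g-f'(V)z\big)+O\big(\|\Omega\|_{H^3}\|z\|_{H^1}\big).\end{aligned}$$
The first term is nonnegative. The functions $h_t$, $h_x$, $h_{xxx}$ and $hV_t+V_x$ are $O(\theta)$ in $L^\infty$. Therefore
$$\dot H\ge-C\theta\lambda^2.\tag{6.2}$$

Since $L_j\partial_xR_j=0$, the quantity $H$ differs from $\int\big(h(\tilde z_x^2-\sum f'(R_j)\tilde z^2)+\tilde z^2\big)$ by $O(\theta\lambda^2)$. Localizing the coercivity of the $L_j$, as in [18, Lemma 4], we obtain
$$\|\tilde z\|_{H^1}^2\le CH+C\big(|\beta^+|^2+|\beta^-|^2+\theta\lambda^2\big).\tag{6.3}$$

*Step 3: Topological argument.* Let $S>T+t_1$, and let $\mathfrak a\in\mathbb R^N$ satisfy $|\mathfrak a|\le\sqrt\theta\,\lambda(S)$. Choose $z(S)$ in the span of the $Y_j^+(S)$ so that $\beta^-(S)=\mathfrak a$. We solve backward as long as
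$$t\ge T+t_1,\qquad\|z\|_{H^1}\le\lambda,\qquad|\beta^-|\le\sqrt\theta\,\lambda.$$

Integrating (6.1) and (6.2) from $S$, we get $|\beta^+|\le C\sqrt\theta\,\lambda$ and $H\le C\theta\lambda^2$. Then (6.3) and (6.1) give $\|\tilde z\|_{H^1}+\sum|a_j|\le C\sqrt\theta\,\lambda$. For $\theta$ small, it follows that $\|z\|_{H^1}\le\lambda/2$.

So an exit at a time later than $T+t_1$ can occur only where $|\beta^-|=\sqrt\theta\,\lambda$. At such a point,
$$\frac d{dt}\frac{|\beta^-|^2}{\lambda^2}\le-2(e_1-\gamma)\theta+C\theta^{3/2}<0.$$
Suppose that every $\mathfrak a$ leads to such an exit. The exit time is then continuous in $\mathfrak a$, and it equals $S$ on the boundary sphere. The normalized value of $\beta^-$ at the exit time defines a retraction of the ball onto its boundary, contrary to Brouwer's theorem.

Hence, for some $\mathfrak a$, we have $\|z\|_{H^1}\le\lambda$ on $[T+t_1,S]$. We let $S\to\infty$ and use weak continuity. This gives a solution $\varphi_T$ with $\|\varphi_T-V\|_{H^1}\le\lambda$ on $[T+t_1,\infty)$. It is a multi-soliton, and $\lambda(T+t_1)\to0$ as $T\to\infty$. ∎

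## A. Appendix

*Proof of Lemma 2.1 (iv).*

*Step 1: Compactness.* Let $u_n$ be bounded in $H^1$, with $M(u_n)=M_0$, $\alpha(u_n)\to0$ and $\limsup E(u_n)\le E_0$. Translate the maximum of $u_n$ to $0$, and let $u$ be a weak limit. Then $u\le u(0)=1$ and $M(u)\le M_0$. By Fatou's lemma,
$$\int\big(u_x^2+u^2(1-u^{p-1})\big)\le2K_0.$$
This is the equality case of (2.1), and the bound on the mass gives $u=Q$. So $u_n\to Q$ in $L^2$, then in $L^{p+1}$, and then in $H^1$. It is therefore enough to prove (iv) when $d(u)$ is small.

*Step 2: Expansion near $Q$.* After translation, $u=Q+\xi$ with $(\xi,Q')=0$ and $\xi$ small in $H^1$. Let $L_0=-\partial_x^2+1-f'(Q)$. Then
$$(\xi,Q)=-\tfrac12\|\xi\|^2,\qquad E(u)-E_0=(L_0\xi,\xi)+O(\|\xi\|_{H^1}^3).$$
On each half-line, $|Q'|$ is a positive null function of $L_0$ which vanishes at $0$. So the form of $L_0$ is nonnegative on $\{\xi(0)=0\}$, and its kernel there is spanned by $Q'$ and $|Q'|$. No nonzero element of this kernel is orthogonal to both $Q$ and $Q'$. Since $f'(Q)$ is a compact perturbation, we deduce that
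$$(L_0\xi,\xi)\ge c\|\xi\|_{H^1}^2-C\xi(0)^2-C(\xi,Q)^2.$$

Finally, $\xi(0)\le\alpha(u)$. The maximum of $u$ is attained in $[-1,1]$, where
$$u(x)\le1-cx^2+\xi(0)+|x|^{1/2}\|\xi\|_{H^1}.$$
Hence $|\xi(0)|\le|\alpha(u)|+C\|\xi\|_{H^1}^{4/3}$. Combining these estimates gives (iv). ∎
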